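\documentclass[abstract=true,paper=a4,fontsize=11pt,DIV=12]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\sG}{\mathsf G}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
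\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1:} \emph{#2}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title{\LARGE Sedimentation of Particles with Inertia of Order One: Derivation of the Vlasov-Stokes Equation for Random Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ rigid spheres of radius $R=1/(6\pi N)$ which move by Newton's law through a Stokes flow in $\R^3$, with no-slip boundary conditions and with arbitrary fixed inertia. The initial positions and velocities are drawn independently from a bounded, compactly supported density. We prove that, on every finite time interval, the system converges in probability to the solution of the Vlasov-Stokes equation, at the optimal rate in the $2$-Wasserstein distance. Up to a number of exceptions which is bounded in probability, all particles stay within $C\sqrt{\log N/N}$ of the mean-field characteristics. Earlier derivations required well-separated initial positions and, in addition, either vanishing inertia or monokinetic data and short times.

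The proof does not keep the particles apart. We derive an explicit law for lubricated binary collisions and combine it with a stability estimate for the microscopic dynamics, in order to show that only boundedly many collisions occur and that no particle collides twice.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the mean-field limit of a sedimenting suspension in which both the inertia of the particles and their effect on the fluid are of order one. We use the microscopic model of H\"ofer and Schubert \cite{HS2}. The particles occupy the balls $D_i=\overline{B_R(X_i)}$, $1\le i\le N$, where $R=1/(6\pi N)$, and they obey
\begin{gather}
\dot X_i=V_i,\qquad \dot V_i=\lambda(g-m_i),\qquad m_i=-N\int_{\partial D_i}\sigma[u_N]n\dd\cH^2,\label{eq:newton}\\
-\Delta u_N+\nabla p_N=0,\ \ \dv u_N=0\ \text{ in }\R^3\setminus\textstyle\bigcup_iD_i,\qquad u_N=V_i\ \text{ in }D_i.\label{eq:stokes}
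\end{gather}
Here $u_N\in\dot H^1(\R^3)$ is the fluid velocity, $\sigma[u_N]=\nabla u_N+\nabla u_N^T-p_N\Id$ is its stress, $n$ is the outer normal of $D_i$, the unit vector $g$ is gravity, and $1/\lambda$ measures the inertia. As in \cite{HS2}, the particles do not rotate. The expected limit of the empirical measure $f_N=\frac1N\sum_i\delta_{(X_i,V_i)}$ is the solution of the Vlasov-Stokes equation
\begin{equation}\label{eq:VS}
\left\{\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\lambda\dv_v\big((g+u-v)f\big)=0,\qquad f(0)=f^0,\\
&-\Delta u+\nabla p=\int(v-u)f\dd v,\qquad\dv u=0.
\end{aligned}\right.
\end{equation}
The main theorem of \cite{HS2} is the estimate
\begin{equation}\label{eq:intro}
\sup_{t\le T}\Big(\W_2(f_N(t),f(t))+\sup_x\|u_N(t)-u(t)\|_{L^2(B_1(x))}\Big)\le C\,\W_2(f_N(0),f^0).
\end{equation}
It is proved there under two restrictions. The inertia has to vanish, that is, $\lambda=\lambda_N\to\infty$, and the initial minimal distance has to be much larger than it is for independent particles. We show that \eqref{eq:intro} holds for every fixed $\lambda>0$ and every $T$, with probability tending to one, if the initial data are independent with a bounded and compactly supported density $f^0$ (Theorem \ref{thm:main}).

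\subsection{Previous results}

\subsubsection*{Derivation of the Vlasov-Stokes equation}
For prescribed positions and velocities, the passage from \eqref{eq:stokes} to the fluid equation in \eqref{eq:VS} is a classical homogenization problem \cite{All,DGR}. Rates and fluctuations for independent particles were found by H\"ofer and Jansen \cite{HJa}. Vlasov-fluid systems have also been obtained formally from Boltzmann equations \cite{BDGR}, and rigorously from models in which a mollified drag force replaces the boundary conditions \cite{FLR,GOPR}.

For the coupled problem \eqref{eq:newton}--\eqref{eq:stokes}, H\"ofer and Schubert treated the regime $\lambda_N\to\infty$ in \cite{HS1,HS2}. The only result for fixed $\lambda$ that we know of is due to H\"ofer, Mecherbet and Schubert \cite{HMS}. It concerns monokinetic data $V_i(0)=w_0(X_i(0))$ with $w_0$ Lipschitz, requires a minimal distance $\gtrsim N^{-1/2}$, and holds for short times. All three papers propagate a lower bound on the minimal distance.

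\subsubsection*{Second-order mean-field limits with binary interaction}
For point particles with a force of size $|x|^{-\alpha}$, Hauray and Jabin \cite{HJ} proved propagation of chaos for $\alpha<1$. Gra\ss\ \cite{Gra} reached larger $\alpha$ by sorting the particles according to their close encounters. The duality method of Bresch, Duerinckx and Jabin \cite{BDJ,DJ} covers square integrable forces and slightly more. These results do not apply to \eqref{eq:newton}. The forces $m_i$ are not sums of pair forces, and they blow up when two spheres touch.

\subsubsection*{Lubrication}
The resistance to the relative motion of two spheres with gap $Rh$ grows like $1/h$ in the normal direction and like $\log(1/h)$ in the tangential directions. We refer to Hillairet and Kela\"i \cite{HK} for the variational justification of such expansions. Maury \cite{Mau} observed that weak lubrication leads to a ``gluey'' contact law, in which a multiple of $\log h$ survives as an additional unknown; see also \cite{Lef}. Our collision law is of this type.

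\subsection{New ingredients and elements of the proof}

Heuristically, the number of pairs which come within distance $CR$ in unit time is of order $N^2R^2\sim1$. So there is no useful minimal distance to propagate. Moreover, one collision changes two velocities by order one. This displaces all other particles by about $1/N\sim R$, which is enough to alter every later collision. The main problem is to exclude a cascade.

\paragraph{Time-integrated stability.}
As in \cite{LP,Gra}, we compare the particles with independent mean-field characteristics. The Lipschitz constant of the interaction is very large at a fixed time, but the matrix $a_{ij}\approx R\int|X_i-X_j|^{-2}\dd t$ has bounded row sums. We write \eqref{eq:stokes} as an exact linear system by means of the orthogonal projections familiar from the method of reflections \cite{HV}. This allows us to compare two microscopic solutions on scales far below $R$.

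\paragraph{Histories.}
We record the labels, the times and the incoming states of the close encounters. The collision law determines the outcome of an encounter from this record, up to an error not much larger than $1/N$. For a fixed record, the stability estimate then shows that the remaining particles have bounded one- and two-particle densities down to scales close to $N^{-3/2}$. The $k$-th encounter is recorded more coarsely than the earlier ones, so that the uncertainty which they cause is negligible. This gives the bound $C^k/k!$ for the probability of $k$ encounters.

\paragraph{Recollisions.}
The mean-field flow might focus two particles which have just separated onto the same point again, and we make no assumption against this. We show instead that such focusing has a rigid structure. It implies that a suitable third particle has a nonzero effect on the distance at the second meeting. Since there are many such particles, Erd\H os's argument for the Littlewood-Offord problem \cite{Erd} shows that a second collision is improbable.

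\subsection{Structure of the paper}
Section \ref{sec:main} contains the main result and the notation. Section \ref{sec:stokes} collects estimates for \eqref{eq:stokes}, and Section \ref{sec:binary} treats a single pair of particles. In Section \ref{sec:apriori} we introduce a stopping time and prove the mean-field estimates up to this time. Section \ref{sec:stab} contains the stability estimate and its probabilistic consequences. In Section \ref{sec:proof} we show that the stopping time equals $T$ with high probability. The proofs of two auxiliary lemmas are given in the appendix.

\section{Main result}\label{sec:main}

\subsection{Derivation of the Vlasov-Stokes equation}
Let $f^0$ be a bounded probability density on $\R^6$ with compact support. By \cite[Theorem 2.1]{HS2}, equation \eqref{eq:VS} has a unique global weak solution for which, locally uniformly in time, $f$ and its velocity moments are bounded and $u$ is bounded and Lipschitz in space. The proof of that theorem also shows that $u$ is H\"older continuous in time, and that $f(t)$ is the push-forward of $f^0$ under the characteristics $\bar Z(t,z)=(\bar X,\bar V)(t,z)$ given by
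\[
\dot{\bar X}=\bar V,\qquad\dot{\bar V}=\lambda(g-\bar m),\qquad\bar m:=\bar V-u(t,\bar X),\qquad\bar Z(0,z)=z.
\]
We write $Z_i=(X_i,V_i)$, $z_i=Z_i(0)$ and $\bar Z_i=\bar Z(\cdot,z_i)$, and similarly $\bar X_i$ and $\bar m_i$. The system \eqref{eq:newton}--\eqref{eq:stokes} is a locally Lipschitz ODE as long as the balls $D_i$ are disjoint.

\begin{thm}\label{thm:main}
Let $\lambda,T>0$, let $f^0$ be a bounded probability density with compact support, and let $z_1,\dots,z_N$ be independent with law $f^0$. There is a constant $C$, depending only on $\lambda$, $T$ and $f^0$, such that the following holds with probability tending to one as $N\to\infty$. The solution of \eqref{eq:newton}--\eqref{eq:stokes} exists on $[0,T]$ without contact, and for all $t\le T$
\begin{align}
\W_2(f_N(t),f(t))&\le C\,\W_2(f_N(0),f^0),\label{eq:mainW}\\
\sup_{x\in\R^3}\|u_N(t)-u(t)\|_{L^2(B_1(x))}&\le CN^{-1/2}\log^3N.\label{eq:mainu}
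\end{align}
Moreover, the number $\mathcal N$ of labels $i$ with $\sup_{[0,T]}|Z_i-\bar Z_i|>C\sqrt{\log N/N}$ satisfies
\begin{equation}\label{eq:mainN}
\lim_{K\to\infty}\limsup_{N\to\infty}\PP(\mathcal N>K)=0.
\end{equation}
\end{thm}

\begin{rem}
\begin{enumerate}[(i)]
\item Since $f(t)$ is bounded, every measure with $N$ atoms has $\W_2$-distance at least $cN^{-1/6}$ from it. Hence the theorem contains \eqref{eq:intro}. As $\W_2(f_N(0),f^0)$ is of order $N^{-1/6}$ in probability \cite{FG}, the rate in \eqref{eq:mainW} is optimal.
\item By exchangeability and \eqref{eq:mainN}, any fixed number of particles follow their independent characteristics with probability tending to one. This is propagation of chaos for the trajectories.
\item The constants depend on $\lambda$. The theorem therefore does not contain the statement of \cite{HS2} for $\lambda_N\to\infty$, which also admits unbounded supports. We do not treat rotations or fluid inertia.
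\end{enumerate}
\end{rem}

\subsection{Notation}
\begin{itemize}
\item The proof uses two large parameters. First $L$ is fixed, depending on $\lambda,T,f^0$. Then $K\in\mathbb N$ is arbitrary, and $N$ is always large depending on both.
\item We write $A\ls B$ if $A\le CB$ with $C$ depending only on $\lambda,T,f^0$, and we use $O(\cdot)$ accordingly. We write $A\la B$ if $A\le(\log N)^CB$ for large $N$, where $C$ may also depend on $L$ and $K$.
\item With $\gamma=10^{-3}$, we use the scales
\begin{gather*}
d=\sqrt{\log N/N},\qquad d_1=N^{-1/2}\log N,\qquad\theta=R\log N,\\
\delta=N^{-1/2+2\gamma},\qquad\eta=N^{-1+\gamma},\qquad\zeta=N^{-3/2+\gamma},\qquad\zeta_k=N^{-2+k\gamma/(2K)}\quad(0\le k\le K).
\end{gather*}
\item $\Phi(x)=\frac1{8\pi}(|x|^{-1}\Id+|x|^{-3}x\otimes x)$ is the Oseen tensor. We set $\Phi_\ell=\Phi*\chi_\ell$, where $\chi_\ell$ is an even mollifier supported in $B_\ell$ with nonnegative Fourier transform.
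\item We fix a Borel representative of $f^0$ and put $f(t,\bar Z(t,z))=e^{3\lambda t}f^0(z)$ and $\rho=\int f\dd v$. Then $u(t,x)=\int\Phi(x-\bar X(t,z))\bar m(t,z)f^0(z)\dd z$ is the convolution of $\Phi$ with a bounded, compactly supported function. Thus $u(t)$ is bounded in $C^{1,1/2}$, $\nabla u$ is continuous in $(t,x)$, and the characteristic flow is $C^1$.
\item We denote by $|\cdot|_p$ the $\ell^p$ norm over the labels, without normalization. For $i\ne j$ we put $r_{ij}=|X_i-X_j|$, $r_{ij}^{\min}=\min_{[0,t]}r_{ij}$ and
\begin{equation}\label{eq:a}
a_{ij}(t)=\frac R{r_{ij}(0)}+\int_0^t\frac R{r_{ij}^2}\dd s.\qquad\text{Then}\quad\frac R{r_{ij}^{\min}}\le\big(1+\sup_{[0,t]}|V_i-V_j|\big)a_{ij}(t).
\end{equation}
\end{itemize}

\section{Some preliminary estimates on the Stokes equation}\label{sec:stokes}

Let $\cH$ be the space of divergence free fields in $\dot H^1(\R^3)$, with $\langle\phi,\psi\rangle=\frac1{6\pi}\int\nabla\phi:\nabla\psi$ and norm $\|\cdot\|$. For a finite union $D$ of closed balls, let $\cH_D$ be the orthogonal complement of the fields vanishing on $D$, and let $P_D$ be the projection onto $\cH_D$. Thus $P_D\varphi$ equals $\varphi$ in $D$ and solves the Stokes equation outside. For $D=\overline{B_1}$ we write $\cH_1$ and $P$. Let $Jv\in\cH_1$ be the field which equals $v\in\R^3$ in $B_1$. By Stokes' law, $J$ is an isometry.

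Let $D\subset\overline{B_\varrho}$, and let $\varphi$ be divergence free in $B_{2\varrho}$. Cutting off the vector potential $\int_0^1s\varphi(sy)\times y\dd s$, we can extend $\varphi|_{B_\varrho}$ to a divergence free field supported in $B_{2\varrho}$, with control of the $C^1$ norm. So $P_D\varphi$ and $\langle\phi,\varphi\rangle$ are defined for $\phi\in\cH_D$, and
\begin{equation}\label{eq:local}
\|P_D\varphi\|\le C_\varrho\|\varphi\|_{C^1(B_{2\varrho})},\qquad|\langle\phi,\varphi\rangle|\le C_\varrho\|\nabla\phi\|_{L^1(B_{2\varrho})}\|\varphi\|_{C^1(B_{2\varrho})}.
\end{equation}
Define $m\in\R^3$ by $m\cdot e=\langle\phi,e\rangle$. Since $e\cdot\phi(y)=6\pi\langle\phi,\Phi(y-\cdot)e\rangle$, we obtain
\begin{equation}\label{eq:far}
|\nabla^k(\phi-6\pi\Phi m)(y)|\le C_{\varrho,k}\|\nabla\phi\|_{L^1(B_{2\varrho})}|y|^{-2-k}\qquad\text{for }|y|\ge4\varrho.
\end{equation}

\subsection{Separated particles}
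The distribution $-\Delta u_N+\nabla p_N$ is supported in $\bigcup_iD_i$. Splitting it accordingly gives $u_N=\sum_iu_i$ with $u_i(x)=\phi_i((x-X_i)/R)$ and $\phi_i\in\cH_1$. Put $\sG(x)\phi=P[\phi(\cdot+x/R)]$ and $\sG_{ij}=\sG(X_i-X_j)$. Then
\begin{equation}\label{eq:system}
\phi_i+\sum_{j\ne i}\sG_{ij}\phi_j=JV_i,\qquad m_i=J^*\phi_i.
\end{equation}
We have $\sG(x)^*=\sG(-x)$. By \eqref{eq:local} and \eqref{eq:far} there is a universal $L_0\ge10$ such that, for $|x|,|y|\ge L_0R$ and $\ell\ge R$, we have $\|\sG(x)\|\le\min\{\frac12,CR/|x|\}$ and
\begin{equation}\label{eq:G}
\begin{aligned}
\|\sG(x)-\sG(y)\|&\ls R|x-y|\big(|x|^{-2}+|y|^{-2}\big),\\
\big\|\sG(x)-\tfrac1NJ\Phi_\ell(x)J^*\big\|&\ls k_\ell(|x|),\qquad k_\ell(r):=\frac{R\ell}{r(r+\ell)}.
\end{aligned}
\end{equation}

\begin{lem}\label{lem:linear}
There is a universal $c_0>0$ with the following property. Let $\ell>0$ be fixed, let $t\le T$, and let $U$ be a set of labels such that
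\begin{equation}\label{eq:small}
r^{\min}_{ij}\ge L_0R\quad(i\neq j\in U),\qquad\sum_{j\in U\setminus\{i\}}k_\ell(r_{ij}^{\min})\le c_0\quad(i\in U).
\end{equation}
Suppose that $\psi_i+\sum_{j\in U\setminus\{i\}}\sG_{ij}\psi_j=\sigma_i$ on $[0,t]$ for $i\in U$.
\begin{enumerate}[(i)]
\item At each time, $|\psi|_p\le C_\ell|\sigma|_p$ for $p=1,\infty$.
\item Suppose also that $\ddot x_i=-\lambda J^*\psi_i$, $x_i(0)=\dot x_i(0)=0$ and $\|\sigma_i\|\le|\dot x_i|+\sum_{j\in U}\alpha_{ij}|x_j|+s_i$, where $\alpha_{ij}=\alpha_{ji}\ge0$ and $\sum_j\int_0^t\alpha_{ij}\ls1$. Then, with a constant which also depends on $\ell$, the numbers $y_i=\sup_{[0,t]}|(x_i,\dot x_i)|+\int_0^t\|\psi_i\|$ satisfy $|y|_p\ls|\int_0^ts|_p$ for $p=2,\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Write the system as $(\Id+\mathsf S+\mathsf E)\psi=\sigma$, where $\mathsf S_{ij}=\frac1NJ\Phi_\ell(X_i-X_j)J^*$ for all $i,j\in U$. The operator $\mathsf S$ is nonnegative, and its entries are bounded by $C_\ell/N$. By \eqref{eq:G}, for small $c_0$ we have $\|\mathsf E_{ij}\|\le e_{ij}$ with a symmetric, time independent matrix $(e_{ij})$ whose row sums are at most $\frac12$. Hence $|\psi|_2\le2|\sigma|_2$, and so $|\mathsf S\psi|_\infty\le C_\ell|\sigma|_\infty$. This gives (i) for $p=\infty$. The case $p=1$ follows by self-adjointness.

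For (ii), let $\Psi_i(s)=\int_0^s\|\psi_i\|$. By (i),
\[
\|\psi_i\|\le\|\sigma_i\|+\sum_je_{ij}\|\psi_j\|+\frac{C_\ell}N|\sigma|_1 .
\]
We first integrate in time and then take the $\ell^p$ norm. Using $|\dot x_i|\le\lambda\Psi_i$ and Schur's test, we find $|\Psi(t')|_p\ls\int_0^{t'}|\Psi|_p+|\int_0^ts|_p$ for $t'\le t$. Gronwall's inequality concludes the proof.
\end{proof}

\subsection{Two close particles}
For $2<|\xi|\le L_0$ write $n=\xi/|\xi|$, $h=|\xi|-2$ and $D=\overline{B_1(\xi/2)}\cup\overline{B_1(-\xi/2)}$. Let $U[v,w]\in\cH_D$ be equal to $v\pm w/2$ in $B_1(\pm\xi/2)$. The field $U[v,0]$ is even and $U[0,w]$ is odd, so they are orthogonal. We define positive symmetric matrices $\cA,\cB$ by
\[
\|U[v,w]\|^2=2\,v\cdot\cA(\xi)v+\tfrac12\,w\cdot\cB(\xi)w .
\]
By symmetry, $\cB(\xi)=\beta_\parallel(h)\,n\otimes n+\beta_\perp(h)(\Id-n\otimes n)$, and $\cA$ has the same form. The following lemma is proved in Appendix \ref{app:two}.

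\begin{lem}\label{lem:two}
Uniformly in $\xi$, we have $|\cA|\ls1$ and $\|\nabla U[v,w]\|_{L^1(B_{2L_0})}+\|U[v,w]\|_{L^2(B_{4L_0})}\ls|v|+|w|$. Moreover,
\[
\beta_\parallel(h)=\frac1{2h}+O(1+|\log h|),\qquad\beta_\perp(h)=\frac13\log\frac1h+O(1),\qquad\cA(\xi)=\cA_0(n)+O(h^c)
\]
for some $c>0$ and a smooth function $\cA_0$ on $\mathbb S^2$.
\end{lem}

Consider two particles $i,i'$ of the $N$-particle system. Let $(x,v)=\frac12(Z_i+Z_{i'})$ and $(R\xi,w)=Z_i-Z_{i'}$. We call $b=u_N-u_i-u_{i'}$ their \emph{ambient field}. Let $\mathfrak e$ be the supremum of $R|\nabla b|$ within distance $3L_0R$ of $X_i$ and $X_{i'}$, and put $\mu=|V_i|+|V_{i'}|+|b(X_i)|+|b(X_{i'})|+\mathfrak e$. If $|\xi|\le L_0$, then $(u_i+u_{i'})(x+R\,\cdot)=U[v,w]-P_D[b(x+R\,\cdot)]$. We test this identity with $U[v',w']$ and use \eqref{eq:local} and Lemma \ref{lem:two}. If $|\xi|>L_0$, we use \eqref{eq:system}. The result is
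\begin{equation}\label{eq:pair}
\begin{aligned}
&\tfrac12(m_i+m_{i'})=\cA(\xi)(v-b(x))+O(\mathfrak e),\quad m_i-m_{i'}=\cB(\xi)w+O(\mathfrak e)&&\text{if }|\xi|\le L_0,\\
&m_i=V_i-b(X_i)+O(\mathfrak e+\mu/|\xi|)&&\text{if }|\xi|>L_0.
\end{aligned}
\end{equation}
We set $\hat m_i=\hat m_{i'}=\frac12(m_i+m_{i'})$ in the first case, and $\hat m_i=m_i$, $\hat m_{i'}=m_{i'}$ in the second. In both cases $|\hat m_i|\ls\mu$, and the $L^2$ norm of $u_i+u_{i'}$ on any unit ball is $O(R\mu)$. At distance at least $5L_0R$ from both particles, \eqref{eq:far} gives
\begin{equation}\label{eq:pairfar}
\Big|\nabla^k\Big(u_i+u_{i'}-\frac1N\sum_{j=i,i'}\Phi(\cdot-X_j)\hat m_j\Big)\Big|\ls\mu\sum_{j=i,i'}\frac{R^2}{|\cdot-X_j|^{2+k}},\qquad k\le2.
\end{equation}

\section{Binary encounters}\label{sec:binary}

\subsection{The collision law}
Let $|\xi_0|>2$ and $w_0\ne0$. If the ray $\xi_0+\R_+w_0$ misses $\overline{B_2}$, we call $(\xi_0,w_0)$ \emph{separating} and put $w_+=w_0$. If it enters $B_2$ at the point $2n_0$, we solve
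\begin{equation}\label{eq:contact}
p'=-\tfrac18|\Lambda|^2,\qquad\Lambda'=-\tfrac23p\Lambda,\qquad n'=\tfrac14\Lambda\times n
\end{equation}
with initial value $(-w_0\cdot n_0,\ \xi_0\times w_0,\ n_0)$. The quantity $I=|\Lambda|^2-\frac{16}3p^2$ is conserved.
\begin{itemize}
\item If $I>0$, then $p$ crosses zero transversally at a finite time. We again call $(\xi_0,w_0)$ separating, and we define $w_+=\frac12\Lambda\times n$ at that time. Then
\begin{equation}\label{eq:wplus}
|w_+|^2=\tfrac14I=\tfrac7{12}|\xi_0\times w_0|^2-\tfrac43|w_0|^2.
\end{equation}
\item If $I<0$, then $p$ stays away from zero, $\Lambda$ decays exponentially, and $n$ converges to some $n_+$. We call $(\xi_0,w_0)$ \emph{sticking} and put $w_+=0$.
\end{itemize}
Data which are separating or sticking are called \emph{nondegenerate}. Both types form open sets.

\begin{prop}\label{pro:collision}
The maps $w_+$ and $n_+$ are locally Lipschitz. Suppose that on an interval $[0,t_*)\subset[0,T]$ we have $|\xi|>2$ and
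\[
R\dot\xi=w,\qquad\dot w=-\lambda\mathbf 1_{|\xi|\le L_0}\cB(\xi)w+F,\qquad|w|+|F|\ls1,\qquad\int\mathbf 1_{|\xi|\le L_0}|F|\dd t\ls R,
\]
with initial value in a fixed compact set of nondegenerate data. Then the following holds on $[0,t_*)$, with constants which also depend on this set.
\begin{enumerate}[(i)]
\item For separating data, $h\ge e^{-CN}$ on $[0,\theta]$, $w(\theta)=w_++O(\theta)$ and $R\xi(\theta)=\theta w_++O(R)$.
\item For sticking data, $h\ge e^{-CN}$ at all times. For $t\ge\theta$ we have $h\le e^{-cN}$ and $|n-n_+|\le C(\theta+e^{-ct/R})$.
\end{enumerate}
\end{prop}

\begin{proof}
Primes denote derivatives with respect to $s=t/R$. Put $\eps=\lambda R$, extend $\beta_\parallel,\beta_\perp$ by zero to $h>L_0-2$, and set
\[
\Pi(h)=\eps\int_h^\infty\beta_\parallel,\qquad p=\Pi(h)-h',\qquad\Lambda=\xi\times w.
\]
For $|\xi|\le L_0$, Lemma \ref{lem:two} gives $\Pi=\frac\eps2\log\frac1h+O(\eps)$ and $\eps\beta_\perp=\frac23\Pi+O(\eps)$. Moreover,
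\begin{equation}\label{eq:polar}
h''+\eps\beta_\parallel h'=-p'=\frac{|\Lambda|^2}{|\xi|^3}+Rn\cdot F,\qquad\Lambda'=-\eps\beta_\perp\Lambda+R\xi\times F,\qquad n'=\frac{\Lambda\times n}{|\xi|^2}.
\end{equation}

\step{1}{Free flight.} On a bounded $s$-interval on which $h\ge\eps^2$ and $h$ is monotone, the friction changes $w$ by at most $\Pi(\eps^2)+C\eps\log N=O(\theta)$. The same is true if $h\ge c$. The forcing changes $w$ by $O(\theta)$ up to time $t=\theta$. By a continuity argument this proves (i) if the ray misses $\overline{B_2}$. Otherwise $h$ decreases to $\eps^2$ in bounded time $s$. At that moment, $(p,\Lambda,n)$ is within $O(\theta)$ of the initial value in \eqref{eq:contact}.

\step{2}{The contact phase.} This phase lasts until $h$ returns to $\eps^2$. During it, $h''\le-h'/(4\eps)+C$ whenever $h'\ge0$. Hence $h'\le C\eps$ and $p\ge\Pi(\eps^2)-C\eps\ge0$. If the phase ends, then $0\le h'\le C\eps$ and $p=O(\theta)$ at its end. Since $\eps\beta_\perp=\frac23(p+h')+O(\eps)$, the functions $p$, $\tilde\Lambda=e^{2h/3}\Lambda$ and $n$ solve \eqref{eq:contact} up to errors $O(\eps|\Lambda|+R|F|)$. Here $\int R|F|\dd s\ls R$. Let $(p_*,\Lambda_*,n_*)$ be the exact solution of \eqref{eq:contact}.

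If $I>0$, the two solutions differ by $O(\theta)$ on bounded intervals. So the phase ends within time $O(\theta)$ of the zero of $p_*$, and then $w=w_++O(\theta)$. Afterwards $h'$ stays nonnegative while $|\xi|\le L_0$, because $h'=0$ implies $h''>0$ by \eqref{eq:polar}. Thus Step 1 applies again and gives the asymptotics in (i).

If $I<0$, then $p_*\ge2c>0$. As long as $p\ge c$, the equation for $\tilde\Lambda$ is exponentially damped. Therefore $\int|\Lambda|\dd s\le C$ and $\int^s|\tilde\Lambda-\Lambda_*|\le C\theta+C\int^s|\Lambda_*||p-p_*|$. The other two equations now show that $E=|p-p_*|+|n-n_*|$ satisfies $E(s)\le C\theta+C\int^s|\Lambda_*|E$. Since $\Lambda_*$ is integrable, $E\le C\theta$ at all times, and the phase never ends. As $h'=\Pi-p\le-c/2$ whenever $\Pi\le c/2$, we have $\Pi\ge c/2$ for $t\ge\theta$. This gives the upper bounds in (ii).

In both cases $\Pi(h)=p+h'$ is bounded, which gives $h\ge e^{-CN}$. The same comparisons, applied to two exact solutions of \eqref{eq:contact}, give the Lipschitz continuity.
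\end{proof}

\subsection{Characteristics which meet twice}
We also call the spatial part $Y$ of a characteristic a characteristic. Its \emph{Jacobi fields} are the solutions of $\ddot y=\lambda(\nabla u(t,Y)y-\dot y)$. We define matrices $\sA,\sB,\sM$, depending on $(t_1,t_0)$, by
\[
y(t_1)=\sA y(t_0)+\sB\dot y(t_0),\qquad\sM=\partial_{t_1}\sB.\qquad\text{Then}\quad\partial_{t_0}\sB=-\sA+\lambda\sB .
\]
Jacobi fields and differences of characteristics satisfy $|\ddot y|\ls|y|+|\dot y|$. So there is $T_0>0$ such that, unless they vanish identically, they have at most one zero in any interval of length $T_0$, and this zero is simple. All times below lie in $[0,T+1]$.

\begin{lem}\label{lem:rigid}
For almost every $(t_0,x,v,v')$ the following holds. If the characteristics $Y,Y'$ through $(t_0,x,v)$ and $(t_0,x,v')$ meet at a time $t_1>t_0$, then the matrices belonging to $Y$ satisfy
\[
\sB=0,\qquad\sA=\vartheta\sM\ \text{ for some }\vartheta\ne0,\qquad(\dot Y'-\dot Y)(t_1)=\sM(v'-v).
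\]
\end{lem}

\begin{proof}
Put $w=v'-v\ne0$ and $W=(\dot Y'-\dot Y)(t_1)\ne0$. We apply the implicit function theorem to one component of $Y'-Y$. It shows that all meeting times lie on the graphs of countably many locally defined $C^1$ functions $t_1(t_0,x,v,v')$. Fix one of them, and let $E$ be the set on which $(Y'-Y)(t_1)=0$. The derivative of a $C^1$ function vanishes almost everywhere on a level set. Thus, almost everywhere on $E$,
\[
\sB=W\otimes\nabla_vt_1,\qquad\sB'=-W\otimes\nabla_{v'}t_1,\qquad\sA-\sA'=W\otimes\nabla_xt_1 .
\]
For fixed $(t_0,x,v)$, the times at which $\sB(\cdot,t_0)$ has rank at most one are $T_0$-separated, because two planes in $\R^3$ contain a common line. Hence $\nabla_{v'}t_1=0$ and $\sB'=0$ almost everywhere on $E$. By symmetry, $\nabla_vt_1=0$ and $\sB=0$.

Put $\vartheta=(\partial_{t_0}+v\cdot\nabla_x)t_1$ and $\vartheta'=(\partial_{t_0}+v'\cdot\nabla_x)t_1$. Differentiating $(Y'-Y)(t_1)=0$ in $t_0$ gives $W\partial_{t_0}t_1=\sA'v'-\sA v$, that is, $\vartheta'W=\sA w$. Next we differentiate $\sB(t_1,t_0)=0$ as $(t_0,x,v)$ moves along $Y$. This gives $\sA=\vartheta\sM$ almost everywhere on $E$, and likewise $\sA'=\vartheta'\sM'$. Liouville's formula gives $\det\sA\det\sM=e^{-3\lambda(t_1-t_0)}=\det\sA'\det\sM'$. So $\vartheta,\vartheta'\ne0$ and $(\det\sA'/\det\sA)^2=(\vartheta'/\vartheta)^3$. On the other hand, $\sA'=\sA(\Id-w\otimes\nabla_xt_1/\vartheta')$ gives $\det\sA'/\det\sA=\vartheta/\vartheta'$. Therefore $\vartheta=\vartheta'$ and $W=\sM w$.
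\end{proof}

In the next proposition, $\Gamma(z)/N$ is the linearized direct effect of a particle with initial value $z$ on one component of $Y_1-Y_2$ at time $t_1$.

\begin{prop}\label{pro:response}
For almost every $(t_0,x_0,v_1,v_2)$ with $\rho(t_0,x_0)>0$ there is $c>0$ with the following properties. Let $Y_k$ be the characteristic through $(t_0,x_0,v_k)$, with matrices $\sB_k$. Let $\mathcal Z$ be the set of zeros of $Y_1-Y_2$ in $[t_0,T+1]$. Then $|Y_1-Y_2|\ge c\dist(\cdot,\mathcal Z)$ on $[t_0,T+1]$. For every $t_1\in\mathcal Z\setminus\{t_0\}$ there are unit vectors $e\perp(\dot Y_1-\dot Y_2)(t_1)$ and $b_*\in\R^6$ such that, with
\[
\Gamma(z)=\lambda\sum_{k=1,2}(-1)^{k-1}\int_{t_0}^{t_1}e\cdot\sB_k(t_1,t)\,\Phi\big(Y_k(t)-\bar X(t,z)\big)\,\bar m(t,z)\dd t,
\]
there is for every $s\in(0,c]$ a set $E\subset\R^6$ with $cs^6\le|E|\le s^6$ and
\begin{enumerate}[(i)]
\item $\Gamma(z+sb_*)-\Gamma(z)\ge c$ for $z\in E$;
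\item $f^0(z)\ge c$, $\ |\bar X(\cdot,z)-Y_k|\ge cs$ on $[t_0,t_1]$, and $\int_{t_0}^{t_1}|\bar X(\cdot,z)-Y_k|^{-1}\le c^{-1}\log\frac1s$, for $z\in E\cup(E+sb_*)$ and $k=1,2$.
\end{enumerate}
\end{prop}

\begin{proof}
The first claim holds because the zeros are simple.

\step{1}{Choice of a third characteristic.} For $t_2\in(t_0,t_0+T_0)$ and $w\in\R^3$, let $Y_*=\bar X(\cdot,z_*)$ be the characteristic through $(t_2,Y_1(t_2),\dot Y_1(t_2)+w)$. There are finitely many times $t$ with $\sB_1(t,t_2)=0$, and $\sM_t=\sM_1(t,t_2)$ is invertible at each of them. For a nonempty set $\cM$ of such times, let $y_\cM$ be the Jacobi field along $Y_1$ with
\[
y_\cM(t_2)=0,\qquad\dot y_\cM(t_2)=\sum_{t\in\cM}\sM_t^{-1}\Phi(\sM_tw)\big(\sM_tw+\dot Y_1(t)-u(t,Y_1(t))\big).
\]
The sum is real analytic in $w\ne0$. Since $\Phi(y)y=y/(4\pi|y|)$, it tends to $\sum_tw/(4\pi|\sM_tw|)\ne0$ as $w\to\infty$ along a ray. So $y_\cM(t_0)\ne0$ for almost every $w$. We claim that the following holds for almost every $(t_0,x_0,v_1,v_2,t_2,w)$.
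\begin{enumerate}[(a)]
\item Lemma \ref{lem:rigid} applies to $(Y_1,Y_2)$ at $t_0$ and to $(Y_1,Y_*)$ at $t_2$, and $z_*$ is a Lebesgue point of $f^0$.
\item $Y_*$ does not meet $Y_2$.
\item None of the vectors $y_\cM(t_0)$ is parallel to $v_2-v_1$.
\end{enumerate}
Property (a) follows by $C^1$ changes of variables. For (b), we use $(t_0,t_2,z_*,x_0,v_2)$ as local coordinates, which is possible since $\sB_1(t_2,t_0)$ is invertible. The characteristics meeting $Y_*$ form a four-parameter family, hence a null set of $(x_0,v_2)$. Property (c) holds because $y_\cM$ does not depend on $v_2$.

By the Lebesgue density theorem along characteristics, for almost every $(t_0,x_0,v_1)$ with $\rho(t_0,x_0)>0$ we have $\rho(t_2,Y_1(t_2))>0$ for a set of times $t_2$ of positive measure. By Fubini's theorem we can therefore choose $(t_2,w)$ such that (a)--(c) hold and $f^0(z_*)>0$.

\step{2}{Choice of $e$.} Let $\cM$ be the set of times in $[t_0,t_1]$ at which $Y_*$ meets $Y_1$. It contains $t_2$, and by (b) it contains neither $t_0$ nor $t_1$. By (a), for $t\in\cM$ we have $\sB_1(t,t_2)=0$ and $w_t:=(\dot Y_*-\dot Y_1)(t)=\sM_tw$. Hence
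\[
\sum_{t\in\cM}\sB_1(t_1,t)\Phi(w_t)\bar m(t,z_*)=y_\cM(t_1)=\sA_1(t_1,t_0)\,y_\cM(t_0).
\]
By (a) and (c), this vector is not parallel to $(\dot Y_1-\dot Y_2)(t_1)$. So we can choose $e$ with $e\cdot y_\cM(t_1)<0$.

\step{3}{Conclusion.} For $b\in\R^6$ put $b^t=\nabla_z\bar X(t,z_*)b$. Choose $b_*$ such that $b_*^t$ is not parallel to $w_t$ for any $t\in\cM$. For $b$ near $b_*$ or $2b_*$, and for small $s$, we then have on $[t_0,t_1]$
\[
|\bar X(\cdot,z_*+sb)-Y_1|\ge c\big(s+\dist(\cdot,\cM)\big),\qquad|\bar X(\cdot,z_*+sb)-Y_2|\ge c.
\]
We rescale time by $s$ around each $t\in\cM$ and use dominated convergence. Uniformly for $b$ near $b_*$, the difference $\Gamma(z_*+sb+sb_*)-\Gamma(z_*+sb)$ converges as $s\to0$ to
\[
\lambda\sum_{t\in\cM}e\cdot\sB_1(t_1,t)\int_\R\big(\Phi(b^t+b_*^t+\sigma w_t)-\Phi(b^t+\sigma w_t)\big)\dd\sigma\ \bar m(t,z_*).
\]
For $b=b_*$ the integral equals $-2\log2\,\Phi(w_t)$, because $\Phi$ is even and $(-1)$-homogeneous. The limit is then $-2\lambda\log2\ e\cdot y_\cM(t_1)>0$. For a small $\kappa>0$, let $E$ be the set of $z\in B_{\kappa s}(z_*+sb_*)$ with $f^0(z),f^0(z+sb_*)\ge f^0(z_*)/2$. As $z_*$ is a Lebesgue point, $E$ has the required properties.
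\end{proof}

\section{A priori estimates up to a stopping time}\label{sec:apriori}

\subsection{Encounters and histories}
Let
\[
\cC=\{(r,w)\in\R^6:|r|\le\varrho(|w|)\},\qquad\varrho(s)=LR/\max\{s,\sqrt{LR}\}.
\]
The function $\varrho$ is $1$-Lipschitz. Starting from time $0$, let $t_k$ be the first time in $\zeta_k\mathbb N$ after $t_{k-1}$ at which $Z_i-Z_{i'}\in\cC$ for two particles that have not been selected before. We select the lexicographically first such pair and call this the \emph{$k$-th encounter}. The two particles are \emph{partners}. They are \emph{free} on $[0,t_k]$ and \emph{flagged} afterwards. Particles which are never selected are always free.

\paragraph{Parameters.} To a time $t_0$ and a state $(Z_i,Z_{i'})$ we associate the parameter $q=(t_0,x,v,w,n)$, where $(x,v)=\frac12(Z_i+Z_{i'})$, $(r,w)=Z_i-Z_{i'}$ and $n=r/|r|$. We let $q$ range over $[0,T+1]\times(B_{C_1})^3\times\mathbb S^2$, where $C_1=4+4\sup|\bar Z|$ and the supremum is over $[0,T]\times\operatorname{supp}f^0$. On this set we use the finite measure $\dd\nu=|w|^{-2}\dd q$. The type of $q$ and the vectors $w_+,n_+$ are those of $(Ln/|w|,w)$.

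The \emph{incoming curves} of $q$ are the characteristics through $(t_0,x,v\pm w/2)$. If $q$ is separating, its \emph{outgoing curves} are the characteristics through $(t_0,x,v\pm w_+/2)$. If $q$ is sticking, both outgoing curves equal the solution of
\[
\ddot Y=\lambda\big(g-\cA_0(n_+)(\dot Y-u(t,Y))\big)
\]
through $(t_0,x,v)$. All these curves are defined on the whole time interval.

Almost every $q$ is nondegenerate. On the separating parameters, preimages of null sets under $q\mapsto(t_0,x,v+w_+/2,v-w_+/2)$ are null sets. Indeed, $w_+$ commutes with rotations, and by \eqref{eq:wplus} the modulus $|w_+|$ has nonzero derivative with respect to $|w|$ when $n$ and $w/|w|$ are fixed. By exhaustion we can therefore fix a set $\cG$, depending on $K$ but not on $N$, with three properties:
\begin{itemize}
\item $\overline\cG$ is a compact set of nondegenerate parameters;
\item the outgoing curves of all separating $q\in\cG$ satisfy Proposition \ref{pro:response} with a common $c$;
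\item $\nu(\{\rho(t_0,x)>0\}\setminus\overline\cG)\le1/K$.
\end{itemize}

\paragraph{Histories.} A \emph{history} $\omega$ of length $k\le K$ lists, for each $l\le k$, the labels $i,i'$ of the $l$-th encounter, its time $t_l$, and the cube $Q_l$ of the grid $\zeta_l\mathbb Z^{12}$ which contains $(Z_i,Z_{i'})(t_l)$. Let $\cT$ be the set of these $2k$ labels. For $i\in\cT$ we write $i'$ for the partner of $i$, and for $i\notin\cT$ we put $i'=i$.

We define \emph{admissible} histories, together with parameters $q_l\in\cG$, by induction. The empty history is admissible. Given an admissible $\omega$, let $\cG(\omega)$ be the set of $q\in\cG$ whose curves stay at distance at least $1/\log N$ from the curves of $q_1,\dots,q_k$ on $[0,T]$. The next encounter is admissible if $\cG(\omega)$ contains a point within distance $\delta$ of the parameter of $t_{k+1}$ and the center of $Q_{k+1}$. We fix one such point as $q_{k+1}$.

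\paragraph{The stopping time.} Define
\[
\Sigma_1(t)=\sum_{\substack{i,j,k\text{ distinct}\\\text{and free at }t}}a_{ij}(t)^2a_{ik}(t)^2,\qquad
\Sigma_2(t)=\sum_{l:\,t_l+\theta\le t}\ \sum_{i\text{ in pair }l}\ \sum_{j\text{ free at }t}\Big(\int_{t_l+\theta}^t\frac R{r_{ij}^2}\dd s\Big)^2 .
\]

\begin{lem}\label{lem:initial}
There is an event $\Omega^0$ with $\PP(\Omega^0)\to1$ on which the following holds.
\begin{enumerate}[label=\textup{(I\arabic*)}]
\item $|z_i-z_j|\ge N^{-2/5}$ and $z_i-z_j\notin\cC$ for $i\ne j$, and $\Sigma_1(0)<N^{-1}\log^5N$.
\item $\#\{j:|\bar X_j(t)-x|\le s\}\ls Ns^3+\log N$ for all $t\le T$, $x\in\R^3$ and $s>0$.
\item $\#\{j:\min_{[0,T]}|\bar X_i-\bar X_j|\le s\}\ls Ns^2$ for all $i$ and all $s\ge d_1$.
\item $u^d(t,x):=\frac1N\sum_j\Phi_d(x-\bar X_j(t))\bar m_j(t)$ satisfies $|u^d-u|\ls d$ on $[0,T]\times\R^3$.
\end{enumerate}
\end{lem}

\begin{proof}
For (I1), use union bounds and Markov's inequality. The part of $\cC$ with bounded $w$ has volume $\la R^3$, and $\mathbb E\Sigma_1(0)\ls N^3R^4$. Since $\rho$ is bounded, a characteristic comes within distance $s$ of a given Lipschitz curve with probability $O(s^2)$, as one sees by looking at $O(1/s)$ times. So (I2) and (I3) follow from Chernoff's bound, applied to dyadic $s$ and to a net of polynomial size. For (I3) we condition on $z_i$.

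In (I4), the summands are $O(1/d)$ and have bounded variance, and their mean is $u*\chi_d=u+O(d)$. By Bernstein's inequality, a deviation larger than $Ad$ has probability at most $CN^{-cA}$ for $A\ge1$. We apply this on a net of polynomial size in $[0,T]\times B_N$. For $|x|\ge N$, both fields are $O(1/N)$.
\end{proof}

On $\Omega^0$, let $\tau$ be the supremum of all $t\le T$ such that the solution exists on $[0,t]$, there are fewer than $K$ encounters before $t$, all of them are admissible, and the following holds on $[0,t]$.
\begin{enumerate}[label=(B\arabic*)]
\item Free particles satisfy $|Z_i-\bar Z_i|\le d_1$.
\item $\Sigma_1\le N^{-1}\log^5N$.
\item $\Sigma_2\le N^{-1}\log^3N$.
\item Flagged particles satisfy $|V_i|\le\log N$ and lie within $N^{-1/4}$ of their outgoing curves.
\item If $q_l$ is separating, then the $l$-th pair satisfies $r_{ii'}\ge2L_0R$ from time $t_l+\theta$ on.
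\end{enumerate}
For an admissible history $\omega$ of length $k$ and for $t\ge t_k$, let $\Omega_\omega(t)\subset\Omega^0$ be the event that $\tau\ge t$, that the first $k$ encounters are those listed in $\omega$, and that there is no further encounter strictly before $t$.

\subsection{Consequences of the stopping conditions}
For $i$ in the $l$-th pair and times after $t_l+\theta$, we put $\hat Z_i=(\hat X_i,\hat V_i)=Z_i$ and $\cA_l=\Id$ in the separating case. In the sticking case we put $\hat Z_i=\frac12(Z_i+Z_{i'})$ and $\cA_l=\cA_0(n_+)$. Here and in \eqref{eq:flagged} below, $x,v,w_+,n_+$ are computed from the true state of the pair at time $t_l$.

\begin{prop}\label{pro:apriori}
If $L$ is large enough, the following holds on $\Omega_\omega(t)$ for all times in $[0,t]$.
\begin{enumerate}[(i)]
\item For $i\in\cT$ we have $r_{ij}^{-1}\la N^{1/2}$ if $j\ne i'$, and $a_{ij}\la N^{-1}$ if $j\in\cT\setminus\{i'\}$. Moreover,
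\begin{equation}\label{eq:isolated}
\sum_{j\ne i'}a_{ij}^2\la N^{-1},\qquad\sum_{j\ne i':\ r_{ij}^{\min}\le s}a_{ij}\la s\quad\text{for all }s>0.
\end{equation}
\item $\sum_{j\ne i'}a_{ij}\ls1$ for all $i$, and $a_{ij}\ls1/L$ as long as $i$ and $j$ are free. The free particles satisfy \eqref{eq:small} for some $\ell\gtrsim1$.
\item $\|\phi_i\|\ls1$ for free particles, and $\mu\ls1$ for flagged pairs.
\item If $i$ is free at time $s$, then $|Z_i-\bar Z_i|(s)+\int_0^s\|\phi_i-J\bar m_i\|\ls d$.
\item Estimate \eqref{eq:mainu} holds.
\item After time $t_l+\theta$, a particle $i$ of the $l$-th pair satisfies $\frac{\mathrm d}{\mathrm dt}\hat V_i=\lambda(g-\hat m_i)$ and
\begin{equation}\label{eq:flagged}
\big|\hat Z_i(t_l+\theta)-(x,v\pm w_+/2)\big|+\int_{t_l+\theta}^t\big|\hat m_i-\cA_l\big(\hat V_i-b(\hat X_i)\big)\big|\dd s\la R.
\end{equation}
Moreover $|\hat Z_i-(Y,\dot Y)|\la\delta$, where $Y$ is the corresponding outgoing curve of $q_l$.
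\end{enumerate}
The solution exists beyond $\tau$, and the inequalities in \textup{(B1)} and \textup{(B4)} are strict at $\tau$.
\end{prop}

\begin{proof}
We argue for $t<\tau$. The estimates bound the velocities from above and the gaps from below, uniformly in $t$. So the solution extends beyond $\tau$, and the estimates extend to $t=\tau$.

\step{1}{Proof of (i).} By (B1) and (B4), each $i\in\cT$ is always within $N^{-1/4}$ of one of its curves. By admissibility, members of different pairs therefore keep a distance $1/(2\log N)$, which gives $a_{ij}\la1/N$.

Let $i$ belong to the $l$-th pair. Then $r_{ii'}(t_l)\la R$, so $1\la a_{ii'}(t_l)$ by \eqref{eq:a}. Now (B2) at time $t_l$ gives $\sum_{j\notin\cT}a_{ij}(t_l)^2\la1/N$. In particular $r_{ij}(t_l)\gg\theta\log N$, so the interval $[t_l,t_l+\theta]$ contributes $O(a_{ij}(t_l))$ to $a_{ij}$. Later times are controlled by (B3). This proves the first estimate in \eqref{eq:isolated}. The remaining claims follow from it, since $R/r_{ij}^{\min}\la a_{ij}$.

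\step{2}{Two free particles.} By induction on $k$, every time in $(t_{k-1},t_k]$ is preceded, by at most $\zeta_1+\dots+\zeta_k\le2\zeta_k$, by a time at which no free pair lies in $\cC$.

Let $i,j$ be free and put $(r,w)=Z_i-Z_j$ and $\Delta_0=|z_i-z_j|\gg d_1$. By (B1) and the Lipschitz continuity of $u$, the quantity $|r|+|w|$ is comparable to $\Delta_0$, and $|w(s)-w(s')|\ls\Delta_0|s-s'|+d_1$. By the first observation, $\Delta_0|r|\gtrsim LR$ at all times.

Consider a time interval of small fixed length, on which $|r|$ attains its minimum $r_*$ at $s_*$. If $r_*\ll\Delta_0$, then $|w(s_*)|\gtrsim\Delta_0$ and $2|r(s)|\ge|r(s)-r(s_*)|\gtrsim\Delta_0|s-s_*|$. So in every case $|r(s)|\gtrsim r_*+\Delta_0|s-s_*|$, and $\int R|r|^{-2}\ls R/(r_*\Delta_0)\ls1/L$. Thus $a_{ij}\ls1/L$, and $r_{ij}\ge L_0R$ for large $L$.

\step{3}{Row sums.} By (I2) and a dyadic decomposition,
\begin{equation}\label{eq:sum}
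\sum_j\frac R{(|x-\bar X_j|+d)^2}\ls1\qquad\text{for all }x\text{ and all times.}
\end{equation}
By (B1), this bounds the contribution to $\sum_ja_{ij}$ of all $j\notin\cT$ with $r_{ij}^{\min}\ge d_1$. If $i$ or $j$ belongs to $\cT$, the remaining terms are controlled by (i). If $i$ is free, then by (I3) only $O(\log^2N)$ free particles satisfy $r_{ij}^{\min}\le d_1$. By (B2), all but one of them have $a_{ij}\la N^{-1/4}$. So they contribute $O(1/L)$. Using (I3) on the dyadic scales above $d_1$, we also obtain
\[
\sum_{j\text{ free}}k_\ell(r_{ij}^{\min})\ls\frac1L+\ell\log\frac1\ell .
\]
This proves (ii) for small $\ell$ and large $L$.

\step{4}{Proof of (iii).} Let $\mu_0$ be the maximum of $\|\phi_j\|$ over the free particles, and let $\mu_1$ be the maximum of $\mu$ over the flagged pairs. Lemma \ref{lem:linear}(i), \eqref{eq:pairfar} and (i) give $\mu_0\ls1+o(1)\mu_1$. For flagged $i$ we have $\sum_{j\ne i'}R/r_{ij}\ls1$ by \eqref{eq:sum}, (I2) and (i). So the ambient field satisfies $|b(X_i)|+\mathfrak e\ls\mu_0+o(1)\mu_1$, and (B4) gives $\mu_1\ls\log N+\mu_0$.

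It follows that $\mu_0\ls1$ and $|b(X_i)|+\mathfrak e\ls1$. Since $\cB\ge0$, equation \eqref{eq:pair} yields $\frac{\mathrm d}{\mathrm dt}(|V_i|^2+|V_{i'}|^2)\ls1+|V_i|^2+|V_{i'}|^2$. Hence $\mu_1\ls1$. By (ii) we also have $\int\mathfrak e\dd s\ls R$.

\step{5}{Proof of (iv).} After shortening the history, we may assume that $s=t$ and $i\in U:=\cT^c$. Put $\psi_i=\phi_i-J\bar m_i$ and $x_i=X_i-\bar X_i$. By \eqref{eq:system}, the setting of Lemma \ref{lem:linear} applies with
\[
\sigma_i=J\dot x_i+Ju(\bar X_i)-\sum_{j\in U\setminus\{i\}}\sG_{ij}J\bar m_j+O\Big(\sum_{j\in\cT}\frac R{r_{ij}}\Big).
\]
We replace $u$ by $u^d$, using (I4). The terms $j\in\cT\cup\{i\}$ of $u^d$ are $O(K/(Nd))$, which is less than $d$. With \eqref{eq:G} we find
\begin{equation}\label{eq:residual}
\|\sigma_i-J\dot x_i\|\ls d+\sum_{j\in U\setminus\{i\}}\Big(k_d(r_{ij})+\alpha_{ij}(|x_i|+|x_j|)\Big)+\sum_{j\in\cT}\frac R{r_{ij}},
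\end{equation}
where $\alpha_{ij}=R(r_{ij}+d)^{-2}+R(|\bar X_i-\bar X_j|+d)^{-2}$. By (ii) and \eqref{eq:sum}, $\sum_j\int\alpha_{ij}\ls1$ and $\sum_j\int k_d(r_{ij})\ls d$. For $j\in\cT$ we have $\int R/r_{ij}\ls(Ra_{ij})^{1/2}\la N^{-3/4}$. Lemma \ref{lem:linear}(ii) with $p=\infty$ now gives (iv).

\step{6}{Proof of (v).} Since $a_{ik}\gtrsim R$ for all $k$, condition (B2) implies $\sum_{i,j\in U}a_{ij}^2\ls\log^5N$. By (I2) there are $O(N\log N)$ pairs with $r_{ij}(t)\le d$. For these pairs $k_d(r_{ij})\ls a_{ij}$, so by the Cauchy-Schwarz inequality their total contribution is $O(N^{1/2}\log^3N)$. All other terms in \eqref{eq:residual} have average $O(d)$ over $i$, by (iv) and \eqref{eq:sum}. Thus Lemma \ref{lem:linear}(i) gives $\frac1N|\psi(t)|_1\ls N^{-1/2}\log^3N$.

The part of $u_j$ generated by $\psi_j$ has $L^2$ norm $O(R\|\psi_j\|)$ on unit balls. The part generated by $J\bar m_j$ differs from $\frac1N\Phi_d(x-\bar X_j)\bar m_j$ by at most a constant times
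\[
\frac{Rd}{(|x-\bar X_j|+d)^2}+\frac{R\,\mathbf 1_{|x-X_j|\le d}}{|x-X_j|}.
\]
The first terms sum to $O(d)$. The second ones overlap at most $O(\log N)$ times, so their sum has $L^2$ norm $O(d)$. Each pair in $\cT$ contributes $O(R)$. Together with (I4) this proves (v).

\step{7}{Proof of (vi).} A free particle has bounded acceleration. By the first observation in Step 2,
\begin{equation}\label{eq:shell}
\big||r|-\varrho(|w|)\big|\ls\zeta_l\qquad\text{for the $l$-th pair at time }t_l .
\end{equation}
This also holds for an encounter at time $\tau$ which is not admissible. For an admissible one, it shows that $(\xi,w)(t_l)$ is at distance $\la\delta$ from the data of $q_l$. By \eqref{eq:pair} and Step 4, Proposition \ref{pro:collision} applies. Together with Lemma \ref{lem:two} and (B5), it gives \eqref{eq:flagged}, with the additional error $C\int_{t_l+\theta}^tR/r_{ii'}$ in the separating case.

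For $j\notin\cT$, the value $u_j(\hat X_i)$ differs from the $j$-th term of $u^d(\hat X_i)$ by $O(R\|\psi_j\|/r_{ij}+Rd/r_{ij}^2)$. Hence $\int|b(\hat X_i)-u(\hat X_i)|\ls d$ by (i), (ii), (iv) and (I4). Gronwall's inequality gives $|\hat Z_i-(Y,\dot Y)|\la\delta$, up to the same additional error.

In the separating case, the two outgoing curves stay at a distance $c>0$ from each other in phase space, with $c$ independent of $N$. As long as the particles stay at distance $c/2$ in phase space, Lemma \ref{lem:morawetz} gives $\int R/r_{ii'}\la R$. A continuity argument concludes the proof of (vi). Finally, (iii), (iv) and (vi) improve (B1) and (B4).
\end{proof}

\section{Stability of the microscopic system and probability estimates}\label{sec:stab}

Let $\omega$ be admissible, let $S$ be a set of labels disjoint from $\cT$, and put $U=(S\cup\cT)^c$. We compare two initial configurations in $\Omega_\omega(t)$ which agree on $U$. In this section and in Step 5 of Section \ref{sec:proof}, $\Delta$ denotes the difference between the two solutions, and $a_{ij}$ is the sum of the two values of $a_{ij}(t)$. For $s\le t$ put
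\[
y_i(s)=\begin{cases}\displaystyle\sup_{[0,s]}|\Delta Z_i|+\int_0^s\|\Delta\phi_i\|&\text{if $i$ is free at time $s$,}\\[2mm]
\displaystyle y_i(t_l)+\theta+\sup_{[t_l+\theta,s]}|\Delta\hat Z_i|+\int_{t_l}^s|\Delta\hat m_i|&\text{if $i$ is in the $l$-th pair and $t_l<s$.}\end{cases}
\]
We abbreviate $y_i=y_i(t)$, $y_S=\sum_{i\in S}y_i$ and $y_\cT=\sum_{i\in\cT}y_i$.

\begin{prop}\label{pro:stab}
If $L$ is large enough, then
\begin{equation}\label{eq:stab}
|y|_{\ell^2(U)}\ls\sum_{k\notin U}|a_{k\cdot}|_{\ell^2(U)}\,y_k,\qquad y_\cT\la N\zeta_K+N^{-1/2}y_S .
\end{equation}
Moreover, the following holds.
\begin{enumerate}[(i)]
\item If $S=\emptyset$, then $|\Delta z_i|\ls\zeta_l$ for $i$ in the $l$-th pair.
\item If $\#S\le2$, then $y_S\ls\zeta+\sum_{k\in S}\min_{[0,t]}|\Delta Z_k|$ and $\max_{j\in U}y_j\ls\zeta+L^{-1/2}y_S$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1:} \emph{Three inequalities.} Let $\alpha_{ij}$ be the sum of the two values of $R/r_{ij}^2$. By \eqref{eq:G}, \eqref{eq:pairfar} and Proposition \ref{pro:apriori}(iii), the field which $j$ induces at $i$ differs between the two solutions by at most a constant times
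\begin{equation}\label{eq:diff}
\alpha_{ij}\big(|\Delta X_i|+|\Delta X_j|\big)+\frac R{r_{ij}}\|\Delta\phi_j\|\qquad\text{or}\qquad\alpha_{ij}\big(|\Delta X_i|+|\Delta X_j|+R\big)+\frac R{r_{ij}}|\Delta\hat m_j| .
\end{equation}
The first bound applies if $j$ is free. The second applies if $j\ne i'$ is flagged, and it is to be summed over $j$ and $j'$. Apart from the term $\alpha_{ij}|\Delta X_i|$, the integral of \eqref{eq:diff} over $[0,s]$ is $O(a_{ij}y_j(s))$. Lemma \ref{lem:linear}(ii) with $p=2$ therefore gives the first inequality in \eqref{eq:stab}, at every time $s\le t$.

Let $i$ be free at time $s$. By \eqref{eq:system}, $\|\Delta\phi_i\|$ is bounded by $|\Delta V_i|$ plus the sum of the terms \eqref{eq:diff}. Since $\sum_j\int_0^s\alpha_{ij}\ls1$, Gronwall's inequality, applied forward and backward in time, gives
\begin{equation}\label{eq:single}
y_i(s)\ls\min_{[0,s]}|\Delta Z_i|+\sum_ja_{ij}(s)y_j(s).
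\end{equation}
Put $\iota(s)=\max_{i\in\cT}\sum_{j\ne i'}a_{ij}y_j(s)$. We apply \eqref{eq:single} to both members of the $l$-th pair at time $t_l$. Both solutions lie in $Q_l$ at this time, and $a_{ii'}(t_l)\ls1/L$. Hence
\begin{equation}\label{eq:before}
y_i(t_l)\ls\zeta_l+\iota(t_l).
\end{equation}
The two values of $(\xi,w)(t_l)$ differ by $O(N\zeta_l)$, and $w_+,n_+$ are locally Lipschitz. So \eqref{eq:flagged}, \eqref{eq:diff} and Gronwall's inequality give
\begin{equation}\label{eq:after}
y_i(s)\la N\zeta_l+\iota(s)\qquad\text{for }s>t_l.
\end{equation}

\step{2}{Conclusion.} By Proposition \ref{pro:apriori}(i), (ii) and the first inequality in \eqref{eq:stab},
\begin{equation}\label{eq:iota}
\iota(s)\la N^{-1/2}y_S+N^{-1}y_\cT(s).
\end{equation}
Inserting this into \eqref{eq:before} and \eqref{eq:after} gives the second inequality in \eqref{eq:stab}.

If $S=\emptyset$, then $\iota(t)\la\zeta_K\le N\zeta_0$. At time $t_l$ only the first $l-1$ pairs are flagged, so \eqref{eq:before} and \eqref{eq:after} give $y_\cT(t_l)\la N\zeta_{l-1}$. Thus $\iota(t_l)\la\zeta_{l-1}$ by \eqref{eq:iota}. As $\zeta_l/\zeta_{l-1}$ is a positive power of $N$, (i) follows from \eqref{eq:before}.

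For $k\in S$ we have $|a_{k\cdot}|_{\ell^2(U)}\ls L^{-1/2}$ by Proposition \ref{pro:apriori}(ii). So \eqref{eq:stab} gives $|y|_{\ell^2(U)}\ls\zeta+L^{-1/2}y_S$. If $\#S\le2$, we insert this into \eqref{eq:single} and absorb the resulting terms $O(y_S/L)$. This proves (ii).
\end{proof}

\begin{cor}\label{cor:prob}
If $L$ is large enough, there is $C_2\ls1$ such that the weights $\pi_\omega=\prod_{l}C_2\zeta_l^{12}$ have the following properties.
\begin{enumerate}[(i)]
\item If the event $\mathcal E$ depends only on $(z_j)_{j\notin\cT}$, then $\PP(\Omega_\omega(t)\cap\mathcal E)\le\pi_\omega\PP(\mathcal E)$.
\item Let $i,j,k\notin\cT$ be distinct, let $s,s'\le t$, let $E\subset\R^6$ be measurable, and let $Q,Q'\subset\R^6$ be cubes of side $\zeta$. Then
\begin{align}
\PP\big(\Omega_\omega(t),\ Z_j(s)\in Q,\ Z_k(s')\in Q'\big)&\ls\pi_\omega\zeta^{12},\label{eq:P1}\\
\PP\big(\Omega_\omega(t),\ (Z_j-Z_i)(s)\in Q,\ (Z_k-Z_i)(s')\in Q'\big)&\ls\pi_\omega\zeta^{12},\label{eq:P2}\\
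\PP\big(\Omega_\omega(t),\ z_i\in E,\ (Z_j-Z_i)(s)\in Q\big)&\ls\pi_\omega\zeta^6\textstyle\int_Ef^0.\label{eq:P3}
\end{align}
\item Let $i$ be in the $l$-th pair, let $j\notin\cT$ and $t\ge t_l+\theta$, and let $Q$ be a cube of side $\eta$. Then $\PP(\Omega_\omega(t),\ (Z_j-\hat Z_i)(t)\in Q)\ls\pi_\omega\eta^6$.
\item The sum of $\pi_\omega$ over all admissible histories of length $k$ which occur up to time $\tau$ is at most $(CL^2)^k/k!$, where $C\ls1$.
\end{enumerate}
\end{cor}

\begin{proof}
Item (i) follows from Proposition \ref{pro:stab}(i) and Fubini's theorem.

For (ii) and (iii), take $S=\{j,k\}$ or $S=\{j\}$. Let $\mathcal E$ be the set of those $(z_n)_{n\notin\cT}$ over which the event in question has a section of positive measure. Consider two configurations in the event which agree on $U$. In (ii), Proposition \ref{pro:stab}(ii) gives $y_S\ls\zeta+y_i\ls\zeta+L^{-1/2}y_S$, and hence $y_S\ls\zeta$. In (iii), Proposition \ref{pro:stab}(ii) and \eqref{eq:stab} give $y_S\ls\eta$. So for fixed data on $U$, the section of $\mathcal E$ in the variables $(z_n)_{n\in S}$ has diameter $O(\zeta)$ or $O(\eta)$, respectively. Now apply (i).

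For (iv), there are at most $N^2$ choices for the $l$-th pair. By \eqref{eq:shell}, the cube $Q_l$ lies in a set of volume $\ls\zeta_l\int_{|w|\le C_1}\varrho(|w|)^2\dd w\ls\zeta_lL^2R^2$. Finally, $\sum_{t_1<\dots<t_k\le T}\prod_l\zeta_l\le(T+1)^k/k!$ for large $N$.
\end{proof}

We now fix $L$. In particular $\sum_\omega\pi_\omega\ls1$, with a constant independent of $K$.

\section{Derivation of the Vlasov-Stokes equation}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1:} \emph{Reduction to an estimate for $\tau$.} We will show that
\begin{equation}\label{eq:tau}
\limsup_{N\to\infty}\PP(\Omega^0\cap\{\tau<T\})\ls1/K.
\end{equation}
Suppose that $\tau=T$. Then Proposition \ref{pro:apriori} gives \eqref{eq:mainu} and $\mathcal N\le2K$, with constants independent of $K$. Let $\bar f_N$ be the empirical measure of the $\bar Z_i$. All $Z_i$ are bounded, so $\W_2(f_N,\bar f_N)\ls d+\sqrt{K/N}\ls d$. The characteristic flow is Lipschitz, so $\W_2(\bar f_N(t),f(t))\ls\W_2(f_N(0),f^0)$. Since $d\ls N^{-1/6}\ls\W_2(f_N(0),f^0)$, we obtain \eqref{eq:mainW}. As $K$ is arbitrary, the theorem follows from \eqref{eq:tau}.

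If $\tau<T$, then by Proposition \ref{pro:apriori} one of the following happens at time $\tau$:
\begin{itemize}
\item the $K$-th admissible encounter takes place;
\item an encounter takes place which is not admissible;
\item equality holds in (B2), (B3) or (B5).
\end{itemize}
The first event has probability at most $C^K/K!$, by Corollary \ref{cor:prob}(i) and (iv). We treat the others in turn.

\step{2}{Encounters which are not admissible.} Choose a compact set $F\subset\{f^0>0\}$ with $\int_{F^c}f^0\le1/K$. Let $\omega$ be admissible of length $k<K$. Suppose that the next encounter involves $i$ and $j$ and is not admissible. Let $t$ be the last point of $t_k+\zeta\mathbb N_0$ with $t\le t_{k+1}$. Then $\Omega_\omega(t)$ occurs. Let $Q$ be the cube of the grid $\zeta\mathbb Z^{12}$ containing $(Z_i,Z_j)(t)$. By \eqref{eq:shell}, all points of $Q$ satisfy $||r|-\varrho(|w|)|\ls\zeta$. We sum \eqref{eq:P3} over the cubes in this shell and over $t,i,j$. This shows that the case $z_i\notin F$ has probability $O(\pi_\omega/K)$.

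Now let $z_i\in F$. The parameters of all points of $[t,t+\zeta]\times Q$ are within $O(N\zeta)\ll\delta$ of the recorded parameter. So they lie outside $\overline{\cG(\omega)}$. They also have the property that $(t_0,x,v+w/2)$ is within $\delta$ of the compact set $\{(s,\bar Z(s,z)):s\le T,\ z\in F\}$. Let $A_N$ be the set of parameters with these two properties. The union of the possible sets $[t,t+\zeta]\times Q$ has volume $\ls\zeta R^2\nu(A_N)$. By \eqref{eq:P1}, the case $z_i\in F$ has probability $\ls\pi_\omega\nu(A_N)$.

On the compact set above we have $f>0$, and hence $\rho>0$ almost everywhere. Therefore $\nu(A_N\setminus\overline\cG)\le1/K+o(1)$. If $q\in\overline\cG\setminus\overline{\cG(\omega)}$, then one of its curves comes within $1/\log N$ of one of at most $4K$ given Lipschitz curves. For fixed $(t_0,w,n)$, each curve of $q$ arises from $(x,v)$ by a flow whose Jacobian is bounded below. So these $q$ have measure $O(K/\log^2N)$. Summing over $\omega$, we obtain a total probability $O(1/K)+o(1)$.

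\step{3}{The conditions (B2) and (B3).} Let $G(r,w)=|r|^{-3}(|w|^2+|r|)^{-1}$. If $i$ and $j$ are free at time $t$, the Cauchy-Schwarz inequality and Lemma \ref{lem:morawetz} give
\begin{equation}\label{eq:aG}
a_{ij}(t)^2\ls R^2\log N\Big(r_{ij}(0)^{-2}+\int_0^tG(Z_j-Z_i)\dd s\Big).
\end{equation}
In the region $R\le|r|\ls1$, $|w|\ls1$, the integral of $G$ is $O(\log N)$. On cubes of side $\zeta$ in this region, $G$ varies by a bounded factor.

We multiply \eqref{eq:aG} by the same estimate for $a_{ik}$. This bounds $\sup_{t\le\tau}\Sigma_1(t)$ by a double integral over times $s,s'$, including point masses at time $0$. In the integrand, $\tau\ge\max\{s,s'\}$, and $i,j,k$ are free at time $\max\{s,s'\}$. We decompose according to the history before that time and apply \eqref{eq:P2}. The result is
\[
\mathbb E\Big[\mathbf 1_{\Omega^0}\sup_{t\le\tau}\Sigma_1(t)\Big]\ls N^3R^4\log^4N\sum_\omega\pi_\omega\ls N^{-1}\log^4N .
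\]
For $\Sigma_2$ we apply the same argument to $Z_j-\hat Z_i$ after time $t_l+\theta$. This curve has bounded acceleration. By Proposition \ref{pro:apriori}(i) we have $r_{ij}\gg\eta$, so cubes of side $\eta$ suffice. Corollary \ref{cor:prob}(iii) gives $\mathbb E[\mathbf 1_{\Omega^0}\sup_{t\le\tau}\Sigma_2(t)]\ls KN^{-1}\log^2N$. By Markov's inequality, equality in (B2) or (B3) has probability $o(1)$.

\step{4}{Reduction of (B5) to a fixed time.} From now on, constants may depend on $K$. Suppose that $r=X_i-X_{i'}$ satisfies $|r(\tau)|=2L_0R$, where $i,i'$ form the $l$-th pair, $q_l$ is separating and $\tau\ge t_l+\theta$. We use the notation of Proposition \ref{pro:response} for the outgoing curves $Y_1,Y_2$ of $q_l$, but write $t^*$ for the meeting time called $t_1$ there. By Proposition \ref{pro:apriori}(vi), $|\tau-t^*|\la\delta$ for some $t^*\in\mathcal Z$. By Proposition \ref{pro:collision}(i) and the bound on the accelerations, $|r|$ increases during a time interval of fixed length after $t_l+\theta$. So $t^*$ is not the initial meeting time.

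Put $t=t^*-N^\gamma\delta<\tau$. On $[t,\tau]$ we have $\dot r=(\dot Y_1-\dot Y_2)(t^*)+O(N^\gamma\delta)$. Hence
\begin{equation}\label{eq:miss}
|e\cdot r(t)|\le N^{-1+7\gamma}.
\end{equation}
The finitely many possible values of $t$ and $e$ are determined by $q_l$. It therefore suffices to show that \eqref{eq:miss} and $\Omega_\omega(t)$ hold simultaneously with probability $o(1)\pi_\omega$, uniformly in $\omega$, $l$ and $t^*$.

Let $s=N^{-4/25}$, let $E$ be the set from Proposition \ref{pro:response}, and put $E'=E\cup(E+sb_*)$. By \eqref{eq:aG}, \eqref{eq:P3} and Markov's inequality, the estimate
\begin{equation}\label{eq:switchable}
\sum_{k\notin\cT:\ z_k\in E'}\ \sum_{j\notin\cT}a_{kj}(t)^2\le s^5
\end{equation}
holds on $\Omega_\omega(t)$ outside an event of probability $\la s\pi_\omega$. Let $\Omega'\subset\Omega_\omega(t)$ be the event that \eqref{eq:miss} and \eqref{eq:switchable} hold. It remains to show that $\PP(\Omega')=o(1)\pi_\omega$.

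\step{5}{Moving $M$ particles.} Consider two configurations in $\Omega'$ which agree outside $S\cup\cT$, where $M=\#S\le CNs^6$. Assume that for $k\in S$ the first has $z_k\in E$ and the second has $z_k+sb_*$. We claim that
\begin{equation}\label{eq:M}
M\le CN^{7\gamma}.
\end{equation}
We mark the second solution by a tilde. Let $b,\tilde b$ be the ambient fields of the $l$-th pair. The estimates below are written for $i$ and $Y_1$, and they hold in the same way for $i'$ and $Y_2$. All time integrals are over $[t_l+\theta,t]$.

\emph{Indirect effects.} By Proposition \ref{pro:apriori}(iv), $y_k\ls s$ for $k\in S$. So \eqref{eq:stab} gives $y_\cT\la\eta+MsN^{-1/2}$, and in particular $|\Delta X_i|\le N^{-3/5}$. By \eqref{eq:stab}, \eqref{eq:switchable} and Proposition \ref{pro:apriori}(i),
\[
\sum_{j\notin S\cup\{i'\}}a_{ij}y_j\la N^{-1/2}Ms^{7/2}+N^{-1}y_\cT\la MN^{-1.06}.
\]
As in \eqref{eq:diff}, this bounds the contribution of all $j\notin S$ to $\int|(\tilde b-b)(\tilde X_i)|$.

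\emph{Direct effects.} The particles in $S$ stay at distance at least $cs/2$ from the pair. By \eqref{eq:far} and Proposition \ref{pro:apriori}(iv), (vi), their contribution to $(\tilde b-b)(\tilde X_i)$ is
\[
H=\frac1N\sum_{k\in S}\Big[\Phi\big(Y_1-\bar X(\cdot,z)\big)\bar m(\cdot,z)\Big]_{z=z_k}^{z=z_k+sb_*},
\]
up to an error with integral $\la\frac MN\delta s^{-2}\le\frac MNN^{-1/6}$. Proposition \ref{pro:response}(ii) gives $\int|H|\la M/N$.

\emph{Linearization.} We show that
\begin{equation}\label{eq:gradient}
\int\sup_{|x-X_i|\le N^{-3/5}}|\nabla b(x)-\nabla u(Y_1)|\la N^{-1/16}.
\end{equation}
Let $\ell=N^{-1/8}$. By \eqref{eq:far} and \eqref{eq:pairfar},
\[
|\nabla(b-b*\chi_\ell)(x)|\ls\sum_{j\ne i'}\frac R{r_{ij}^2}\min\Big\{1,\frac\ell{r_{ij}}\Big\}.
\]
We distinguish whether $r_{ij}^{\min}\le\sqrt\ell$ or not. By \eqref{eq:isolated} and Proposition \ref{pro:apriori}(ii), the time integral is $\la\sqrt\ell$. Next, Proposition \ref{pro:apriori}(v) gives $|\nabla(b-u)*\chi_\ell|\la\ell^{-5/2}N^{-1/2}$. Finally, $|\nabla u*\chi_\ell(x)-\nabla u(Y_1)|\ls\sqrt\ell$. This proves \eqref{eq:gradient}.

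We insert these estimates into \eqref{eq:flagged}. The function $x=\Delta X_i$ has data $O(\eta)$ at time $t_l+\theta$, and
\[
\int\big|\ddot x+\lambda\dot x-\lambda\nabla u(Y_1)x-\lambda H\big|\le\eta+N^{-1/20}\Big(\frac MN+\sup|x|\Big).
\]
By Duhamel's formula, $\sup|x|\la\eta+M/N$. Using the formula once more, for both partners, we obtain
\[
e\cdot\Delta r(t)=\frac1N\sum_{k\in S}\big(\Gamma(z_k+sb_*)-\Gamma(z_k)\big)+O(\eta)+o\Big(\frac MN\Big)\ge\frac{cM}{2N}-C\eta .
\]
Here we have moved the initial and final times by $O(N^\gamma\delta)$, which costs $O(\frac MNN^\gamma\delta/s)$. Since both configurations satisfy \eqref{eq:miss}, the claim \eqref{eq:M} follows.

\step{6}{Conclusion.} Let $\mathcal E$ be the set of those $(z_j)_{j\notin\cT}$ over which $\Omega'$ has a section of positive measure. By Corollary \ref{cor:prob}(i), it suffices to show that $\PP(\mathcal E)=o(1)$.

We have $f^0\ge\frac c2(\mathbf 1_E+\mathbf 1_{E+sb_*})$. So each $z_j$ can be sampled as follows. With probability $c|E|$ the label is declared \emph{movable}, and then $z_j=z_j'+\sigma_jsb_*$, where $z_j'$ is uniform in $E$ and $\sigma_j\in\{0,1\}$ is an independent fair coin. Otherwise $z_j$ is drawn from the normalized remainder of $f^0$. With probability $1-o(1)$, the number $n$ of movable labels is comparable to $Ns^6=N^{1/25}$.

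We condition on everything except the coins. Then $\mathcal E$ becomes a subset of $\{0,1\}^n$. By \eqref{eq:M}, every maximal chain in $\{0,1\}^n$ contains at most $CN^{7\gamma}$ of its elements. A uniformly random maximal chain contains a given point with probability at least $\binom n{\lfloor n/2\rfloor}^{-1}$. So the conditional probability of $\mathcal E$ is at most
\[
CN^{7\gamma}\,2^{-n}\binom n{\lfloor n/2\rfloor}\le CN^{7\gamma-1/50}\longrightarrow0 .
\]
Thus equality in (B5) has probability $o(1)$. This proves \eqref{eq:tau} and the theorem.
\end{proof}

\appendix
\section{Resistance of two close spheres}\label{app:two}

The leading terms of $\beta_\parallel$ and $\beta_\perp$ are classical. We prove the form that we need by the usual method of explicit lubrication fields, cf.\ \cite{HK}.

\begin{proof}[Proof of Lemma \ref{lem:two}]
The bounds on $\cA$ and $U[v,0]$ follow from \eqref{eq:local}. For the rest we may assume that $h$ is small and $n=e_3$. Write $x=(x',x_3)$. The half width of the gap is
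\[
H(x')=\tfrac h2+1-\sqrt{1-|x'|^2}=\tfrac12(h+|x'|^2)\big(1+O(|x'|^2)\big).
\]
Let $\Omega_\varrho=\{|x'|<\varrho,\ |x_3|<H\}$ and $\Omega=\Omega_{1/2}$. For $|x'|\ge\frac12$ we replace $H$ by a smooth extension to $\R^2$ which is uniformly positive and does not exceed the half width. Put $\varsigma=x_3/H$, so that the balls lie in $\{\pm\varsigma\ge1\}$. Let $\chi$ be a smooth cutoff which equals one on $B_4$. We use that $\|H^{-1/2}\|_{L^2(\Omega)}\ls1$, and that a field $\varphi$ vanishing on $D$ satisfies $\int|\varphi|^2\dd x_3\ls H^2\int|\nabla\varphi|^2\dd x_3$ on each vertical segment in $\Omega$.

\step{1}{Reduction to test fields.} Suppose that $\psi\in\cH$ equals $\pm w/2$ on the balls and that
\begin{equation}\label{eq:test}
|\langle\psi,\varphi\rangle|\ls\|\varphi\|\qquad\text{for all }\varphi\in\cH\text{ vanishing on }D.
\end{equation}
Then $\|U[0,w]-\psi\|\ls1$ and $\|U[0,w]\|^2=\|\psi\|^2+O(1)$. The fields $\psi$ below are uniformly Lipschitz outside $\Omega_{1/4}$. In $\Omega$ they satisfy $|\psi|\ls H^{-1/2}$ and $|\nabla\psi|\ls H^{-3/2}$. So $\|\psi\|_{L^2}+\|\nabla\psi\|_{L^1}\ls1$, which gives the bounds on $U[0,w]$.

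\step{2}{Tangential motion, $w=2e_1$.} Let $\Theta=\frac H2(1+\varsigma^2)$ for $|\varsigma|\le1$ and $\Theta=|x_3|$ otherwise. Put $\psi=-\curl(\chi\Theta e_2)$. In $\Omega$ we have $\psi=(\varsigma,0,\frac12(\varsigma^2-1)\partial_1H)$. Thus $\partial_3\psi_1=1/H$, and all other derivatives are $O(H^{-1/2})$. Since $\int_\Omega H^{-1}\partial_3\varphi_1=0$, \eqref{eq:test} holds. Hence $12\pi\beta_\perp=\int_\Omega H^{-2}+O(1)=4\pi\log\frac1h+O(1)$.

\step{3}{Normal motion, $w=2e_3$.} Let $\Xi=(3\varsigma-\varsigma^3)/2$ for $|\varsigma|\le1$ and $\Xi=\operatorname{sign}\varsigma$ otherwise. Put $\psi=\frac12\curl(\chi\Xi\,e_3\times x)$. In $\Omega$,
\[
\psi'=-\frac{3x'(1-\varsigma^2)}{4H}=O(H^{-1/2}),\qquad\psi_3=\Xi+\tfrac12x'\cdot\nabla'\Xi=O(1).
\]
Each horizontal derivative costs a factor $H^{-1/2}$, and each vertical derivative a factor $H^{-1}$. The field $\partial_3^2\psi'=\frac32x'/H^3$ is the gradient of a radial function $p(x')$, which we normalize to vanish at $|x'|=\frac12$. So $\Delta\psi-\nabla(p+\partial_3\psi_3)=O(H^{-3/2})$ in $\Omega$. We test this with $\varphi$ times a cutoff in $x'$ which equals one on $\Omega_{1/4}$, and obtain \eqref{eq:test}. Hence
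\[
12\pi\beta_\parallel=\int_\Omega|\partial_3\psi'|^2+O(|\log h|)=\frac32\int_{|x'|<1/2}\frac{|x'|^2}{H^3}\dd x'+O(|\log h|)=\frac{6\pi}h+O(|\log h|).
\]

\step{4}{Convergence of $\cA$.} Let $|v|=1$, $\varphi=U[v,0]-v$ and $E(\varrho)=\int_{\Omega_\varrho}|\nabla\varphi|^2$. For $\sqrt h\le\varrho\le\frac14$, we multiply $\varphi$ in $\Omega_{2\varrho}$ by a cutoff in $x'$ which vanishes on $\Omega_\varrho$ and equals one near $|x'|=2\varrho$. The resulting divergence has mean zero in $\Omega_{2\varrho}\setminus\Omega_\varrho$, and its $L^2$ norm is $\ls\varrho\,(E(2\varrho)-E(\varrho))^{1/2}$. In the variables $(x'/\varrho,x_3/\varrho^2)$ this domain is uniformly Lipschitz. So the divergence can be corrected by Bogovski\u\i's operator, with constant $O(1/\varrho)$. As $U[v,0]$ minimizes the Dirichlet energy, we get $E(2\varrho)\ls E(2\varrho)-E(\varrho)$. Iteration gives $E(h^{1/4})\ls h^c$.

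For $h'\in[h/2,2h]$, the map $\Psi(x)=x+\frac12(h'-h)\chi\Xi e_3$ is a $C^{1,1}$ diffeomorphism which translates the balls to those with gap $h'$. It satisfies $|\nabla\Psi-\Id|\ls h/H$ and $|\nabla^2\Psi|\ls h/H^2$. The field $v+\big((\det\nabla\Psi)^{-1}\nabla\Psi\,\varphi\big)\circ\Psi^{-1}$ is divergence free and is a competitor for the gap $h'$. Therefore
\[
v\cdot\cA((2+h')e_3)v-v\cdot\cA((2+h)e_3)v\ls h+\int_\Omega\frac hH|\nabla\varphi|^2\ls h^{1/2}+E(h^{1/4}).
\]
We exchange the roles of $h$ and $h'$ and sum over dyadic scales. This gives the limit $\cA_0$ and the rate. By symmetry, $\cA_0(n)$ is a fixed linear combination of $\Id$ and $n\otimes n$.
\end{proof}

\section{A Morawetz type estimate}

\begin{lem}\label{lem:morawetz}
Let $r$ be a curve in $\R^3$, defined on a subinterval of $[0,T]$, with $R\le|r|\ls1$ and $|\dot r|+|\ddot r|\ls1$. Then
\[
\int\frac{|\dot r|^2+|r|}{|r|}\dd t\ls\log N.
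\]
\end{lem}

\begin{proof}
The function $\varphi(x)=|x|\log(|x|/R)$ satisfies $\nabla^2\varphi\ge|x|^{-1}\Id$ and $|\nabla\varphi|\ls\log N$ for $R\le|x|\ls1$. Hence $\frac{\mathrm d^2}{\mathrm dt^2}\varphi(r)\ge|\dot r|^2/|r|-C\log N$. Integrating in time gives the claim.
\end{proof}

\end{document}
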